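\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{fct}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ntn}[thm]{Notation}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{qst}[thm]{Question}
\newtheorem{dsc}[thm]{Discussion}
\newtheorem{clm}{Claim}[thm]

\newcommand{\eps}{\varepsilon}
\newcommand{\FB}{\mathfrak{B}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CV}{\mathcal{V}}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\pos}{pos}

\title{Universal Banach spaces - isomorphic embeddings and the continuum hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there is a Banach space of density $\aleph_1$ containing an
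isomorphic copy of every Banach space of density $\aleph_1$ if and only if the
continuum hypothesis holds. The same follows for universal Boolean algebras and
compact spaces. We also prove that there is no isomorphically universal Banach
space of regular density $\lambda$ if $\mu^+<\lambda<2^\mu$ for some $\mu$.
Shelah and Usvyatsov had shown the latter for isometric embeddings.
\end{abstract}

\maketitle

\section{Introduction and preliminaries}

This paper is about the class of Banach spaces and the densities in which it has
a universal member. There are two natural notions of embedding for this class,
and hence two notions of universality.

\begin{dfn}
\begin{enumerate}
\item A linear map $T:Y\to X$ is a \emph{$K$-embedding} if
$\|y\|\le\|Ty\|\le K\|y\|$ for all $y\in Y$. We say that $Y$ \emph{embeds} in $X$
if there is a $K$-embedding for some natural number $K$.
\item A Banach space of density $\lambda$ is \emph{isomorphically universal} if
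every Banach space of density at most $\lambda$ embeds in it. It is
\emph{isometrically universal} if one can always take $K=1$.
\end{enumerate}
\end{dfn}

If $2^{<\lambda}=\lambda$, there are universal spaces of both kinds
(Fact~\ref{fct_exist}). So the question is:

\begin{qst}\label{qst_main}
Can there be a universal Banach space of density $\lambda$ when
$\lambda<2^{<\lambda}$?
\end{qst}

Shelah and Usvyatsov \cite[Section 2]{ShUs} proved that Banach spaces have the
strong order properties $SOP_n$. Using \cite{Sh500}, they concluded that an
isometrically universal space of regular density $\lambda$ can exist only if
$\lambda=\lambda^{<\lambda}$, or $\lambda=\mu^+$ and $2^{<\mu}\le\lambda$. This
leaves two problems.

The first concerns isomorphic embeddings, which are the usual ones in analysis.
They do not preserve the formulae exemplifying $SOP_n$. Nonexistence of
isomorphically universal spaces was obtained in particular forcing extensions, by
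Brech and Koszmider \cite{BK1} for density $2^{\aleph_0}$, and by D\v zamonja
\cite{Dz1,Dz2} for $\aleph_1$ and other successor cardinals. From cardinal
arithmetic alone, D\v zamonja \cite{Dz1} obtained it for a restricted class of
embeddings between $C(L)$ spaces, the ``very positive'' ones. See \cite{Ko} for a
survey, and \cite{BMR} for recent work on spaces with an unconditional basis.

The second concerns the least uncountable density. The theorem of \cite{ShUs}
says nothing about $\aleph_1$, even for isometries. An order property alone
cannot settle this case, since a universal linear order of size $\aleph_1$ is
consistent with the failure of the continuum hypothesis (CH) \cite{Sh100}.

We solve both problems in ZFC.

\begin{thm}\label{thm_main}
Suppose there is an isomorphically universal Banach space of uncountable density
$\lambda$.
\begin{enumerate}
\item If $\lambda=\aleph_1$, then CH holds.
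\item If $\lambda$ is regular, then either $\lambda=\lambda^{<\lambda}$, or
$\lambda=\mu^+$ for an uncountable $\mu$ with $2^{<\mu}\le\lambda$.
\item If $\lambda$ is singular and $\lambda<\aleph_\lambda$, then $\lambda$ is a
strong limit.
\end{enumerate}
\end{thm}

The converses of (1) and (3) hold by Fact~\ref{fct_exist}. The instances of
Question~\ref{qst_main} which we do not settle are listed in~\ref{dsc_open}.

The general scheme is due to Kojman and Shelah \cite{KjSh}. One builds many
structures, finds two whose embeddings (nearly) coincide at one place, and
reflects this coincidence by elementarity. They did this with club guessing for
linear orders, and without it for a specially designed theory which has a
universal model in $\aleph_1$ only under CH. Our task is to find features of
Banach spaces which survive an arbitrary distortion of the norm. In Section 2 the
feature is the root of a $\Delta$-system. At $\aleph_1$ it is a finite pattern
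describing the stages at which the values of a functional become determined.
Section 3 prepares this argument and Section 4 carries it out.

We will use two known facts.

\begin{fct}\label{fct_exist}
For an infinite cardinal $\lambda$, each of the following implies the next.
\begin{enumerate}
\item $2^{<\lambda}=\lambda$.
\item Some Boolean algebra of size $\lambda$ contains copies of all Boolean
algebras of size at most $\lambda$.
\item Some compact space of weight $\lambda$ maps continuously onto all nonempty
compact spaces of weight at most $\lambda$.
\item There is an isometrically universal Banach space of density $\lambda$.
\item There is an isomorphically universal Banach space of density $\lambda$.
\end{enumerate}
\end{fct}

The first implication comes from special models \cite[Section 5.1]{CK}. The next
two come from Stone duality and the embedding $Y\subseteq C(B_{Y^*})$; see
\cite[Fact 1.1]{BK1}. The second fact is Shelah's club guessing theorem, in the
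form given in \cite[Facts 3.8, 3.9]{KjSh}.

\begin{fct}\label{fct_guess}
Let $\mu$ be an infinite cardinal and let $\kappa>\mu^+$ be regular. There are a
set $S\subseteq\kappa$, increasing sequences
$c_\delta=\{\alpha_{\delta,i}:i<\mu\}$ cofinal in $\delta$ for $\delta\in S$, and
sets $\CQ_\beta$ of size less than $\kappa$ for $\beta<\kappa$, such that:
\begin{enumerate}
\item if $\alpha=\alpha_{\delta,i+1}$, then
$c_\delta\cap\alpha\in\bigcup_{\beta<\alpha}\CQ_\beta$;
\item every club of $\kappa$ includes some $c_\delta$.
\end{enumerate}
\end{fct}

\begin{ntn}
The scalars are real. The complex case follows, because a real space embeds in
its complexification and a complex embedding is also a real one. The dual unit
ball of the space $X$ is denoted by $M$, and always carries the weak$^*$ topology.
We identify a Boolean algebra with the algebra of clopen subsets of its Stone
space. A \emph{model} is an elementary submodel of $(H(\chi),\in)$ for a large
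regular $\chi$.
\end{ntn}

\section{Densities far from the GCH}

\begin{thm}\label{thm_far}
Let $\mu$ be infinite and $\kappa$ regular, with
$\mu^+<\kappa\le\lambda<\kappa^{+\kappa}$. There are Banach spaces $Y_r$,
$r\subseteq\mu$, of density at most $\kappa$, such that for every Banach space $X$
of density at most $\lambda$, the space $Y_r$ embeds in $X$ for at most $\lambda$
many $r$.
\end{thm}

\begin{proof}
Fix the objects of Fact~\ref{fct_guess}. For $r\subseteq\mu$, $\delta\in S$ and
$i<\mu$ put
\[
A^r_\delta=\{\alpha_{\delta,i'+1}:i'\in r\},\qquad
\rho^r_{\delta,i}=A^r_\delta\cap\alpha_{\delta,i+1}.
\]
Let $Y_r$ be the closed span in $\ell_\infty(\kappa)$ of the indicator functions
of these sets.

Fix $X$ and let $\eps=1/25$. Given $b\in X$ and a $\mathbb Q$-linear subspace
$V\subseteq X$, consider the following game of length $n$. At step $l=1,\dots,n$
the first player picks $z_l\in V$, and the second must answer with $b_l\in V$ such
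that
\[
\bigl|\,\|z_l+b_l\|-\|z_l+b\|\,\bigr|<\eps .
\]
Call $c\in X$ a \emph{center of $b$ over $V$} if there is $K$ such that, for every
$n$, the second player has a strategy ensuring
$\|b_1+\dots+b_n-nc\|\le K+n\eps$. The estimate in the following claim does not
involve $K$, and this is why distortion will not matter.

\begin{clm}\label{clm_center}
If $c$ and $c'$ are centers of $b$ over $V$, then $\|c-c'\|\le12\eps$.
\end{clm}

\begin{proof}
Let the first player repeat one vector $z\in V$ against the strategy for $c'$.
For large $n$, the average of the answers is a vector $a\in V$ with
$\|a-c'\|\le2\eps$ and $\|z+a\|\le\|z+b\|+\eps$. Letting $n\to\infty$ we also get
$\|z+c'\|\le\|z+b\|+2\eps$. The same applies to $c$. So there are $d,d'\in V$
within $2\eps$ of $c,c'$ respectively, and
\[
\|z+d'\|\le\|z+b\|+4\eps\quad\text{for all }z\in V.
\]

Now play against the strategy for $c$. Put $w_0=n(d'-d)$. At step $l$ pick
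$z_l=w_{l-1}-d'$, and put $w_l=z_l+b_l$. Then
\[
\|w_l\|\ge\|z_l+b\|-\eps\ge\|z_l+d'\|-5\eps=\|w_{l-1}\|-5\eps .
\]
On the other hand, $w_n=b_1+\dots+b_n-nd$ has norm at most $K+3n\eps$. Hence
$n\|d'-d\|\le K+8n\eps$ for all $n$, so $\|d'-d\|\le 8\eps$.
\end{proof}

Let $D$ be a dense subset of $X$ of size at most $\lambda$. There is a family
$\CP$ of at most $\lambda$ nonempty subsets of $D$, each of size at most $\kappa$,
such that every subset of $D$ of size at most $\kappa$ is covered by fewer than
$\kappa$ members of $\CP$. This is seen by induction on
$\lambda<\kappa^{+\kappa}$. For $\lambda=\kappa$ take $\CP=\{D\}$. In a larger
successor cardinal every set of size $\kappa$ is bounded, and a larger limit
cardinal has cofinality less than $\kappa$. In both cases take the union of the
families for the initial segments. Enumerate each $P\in\CP$ as
$\{x^P_\xi:\xi<\kappa\}$, and let $V^P_\alpha$ be the rational span of
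$\{x^P_\xi:\xi<\alpha\}$.

Suppose $T_r:Y_r\to X$ is a $K_r$-embedding. Choose $g_r:S\to D$ with
$\|g_r(\delta)-T_r1_{A^r_\delta}\|<\eps$, and choose $\CP_r\subseteq\CP$ of size
less than $\kappa$ covering its range. There is a club $E_r\subseteq\kappa$ each
of whose members is $N\cap\kappa$ for a model $N$ containing $r$ and all these
objects. Pick $\delta\in S$ with $c_\delta\subseteq E_r$. Put $b=g_r(\delta)$ and
pick $P\in\CP_r$ with $b\in P$.

\begin{clm}\label{clm_root}
For $i<\mu$ and $\alpha=\alpha_{\delta,i+1}$, the vector
$T_r1_{\rho^r_{\delta,i}}$ is a center of $b$ over $V^P_\alpha$.
\end{clm}

\begin{proof}
Let $N$ witness $\alpha\in E_r$, and write $\rho=\rho^r_{\delta,i}$. Every member
of $N$ of size less than $\kappa$ is a subset of $N$. So $P\in N$ and
$P\cap N\subseteq V^P_\alpha\subseteq N$. For the same reason
$c_\delta\cap\alpha\in N$, and therefore $\rho\in N$.

Put $\beta_1=\alpha_{\delta,i}+1$. Suppose that at step $l$ we have
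$\alpha_{\delta,i}<\beta_l<\alpha$, and the first player picks $z_l$. Take a
rational interval $R$ of length less than $\eps$ containing $\|z_l+b\|$. The
conditions
\[
\delta'\in S,\quad \delta'>\beta_l,\quad A^r_{\delta'}\cap\beta_l=\rho,\quad
g_r(\delta')\in P,\quad \|z_l+g_r(\delta')\|\in R
\]
have their parameters in $N$ and hold for $\delta'=\delta$. So they hold for some
$\delta_l\in N$. Answer with $b_l=g_r(\delta_l)$ and put $\beta_{l+1}=\delta_l$.

The sets $A^r_{\delta_l}\setminus\rho\subseteq[\beta_l,\beta_{l+1})$ are pairwise
disjoint. Hence $\|\sum_l1_{A^r_{\delta_l}}-n1_\rho\|\le1$, and so
$\|\sum_lb_l-nT_r1_\rho\|\le K_r+n\eps$.
\end{proof}

There are at most $\lambda$ triples $(\delta,P,b)$, so it suffices to show that
the triple determines $r$. If $r$ and $s$ have the same triple, the two claims
give
\[
\|T_r1_{\rho^r_{\delta,i}}-T_s1_{\rho^s_{\delta,i}}\|\le12\eps
\quad\text{for all }i<\mu .
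\]
Suppose $i\in r\setminus s$. Then $\rho^s_{\delta,i+1}=\rho^s_{\delta,i}$ while
$\rho^r_{\delta,i+1}\ne\rho^r_{\delta,i}$. Thus
$1\le\|T_r(1_{\rho^r_{\delta,i+1}}-1_{\rho^r_{\delta,i}})\|\le24\eps$, a
contradiction. By symmetry, $r=s$.
\end{proof}

\begin{cor}\label{cor_far}
There is no isomorphically universal Banach space of density $\lambda$ in either
of the following cases:
\begin{enumerate}
\item $\lambda$ is regular and $\mu^+<\lambda<2^\mu$ for some infinite $\mu$;
\item $\lambda<\aleph_\lambda$ is singular and is not a strong limit.
\end{enumerate}
\end{cor}

\begin{proof}
In (1) use $\kappa=\lambda$. In (2) write $\lambda=\aleph_\alpha$ with
$\alpha<\lambda$, and choose $\mu$ with $\cf\lambda\le\mu<\lambda\le2^\mu$. By
K\"onig's theorem $\lambda<2^\mu$. Use $\kappa=(\mu^++|\alpha|)^+$.
\end{proof}

\section{Exhausting the distortion}

Club guessing may fail at $\aleph_1$, and there we will study functionals instead
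of vectors. If a measure of norm one gives mass $1$ to a set $W$, then we know its
value on every set which includes $W$ or misses $W$. A measure of norm $K$ has
spare mass, and we know nothing of the sort. The next proposition finds
functionals whose spare mass is already used up. Passing to a nearly extremal
configuration goes back to James \cite{Ja}; for related arguments in spaces of
continuous functions see Lindenstrauss and Pe\l czy\'nski \cite{LP} and Plebanek
\cite{Pl}.

\begin{prp}\label{prp_exh}
Let $D$ be a countably infinite set, let $\FB$ be an algebra of subsets of $D$
containing the finite sets, and let $L$ be its Stone space. Let
$T:C(L^\omega)\to X$ be a $K$-embedding. Then there are a finitely additive map
$S:\FB\to X$, functionals $f^p_d\in M$ for $p<\omega$ and $d\in D$, and countable
sets $Z_W\subseteq X$ for $W\in\FB$, with the following properties.
\begin{enumerate}
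\item For every $f\in M$, the total variation of $f\circ S$ is at most $K$.
\item For every finite $\mathcal F\subseteq\FB$ there is $p<\omega$ such that the
following holds. Let $W,B\in\mathcal F$, let $F$ be in the closure of
$\{f^p_d:d\in W\}$, and let $f\in M$ agree with $F$ on $Z_W$. Then
\[
W\subseteq B\ \Rightarrow\ f(SB)\ge\tfrac78,\qquad
W\cap B=\emptyset\ \Rightarrow\ f(SB)\le\tfrac18 .
\]
\end{enumerate}
\end{prp}

\begin{proof}
Let $\eta=1/32$. We regard $D$ as the set of isolated points of $L$. For $f\in M$,
let $\mu_f$ be the measure on $L^\omega$ representing $f\circ T$. It has norm at
most $K$. For a finite partial function $\sigma$ from $\omega$ to $D$, the set
$[\sigma]=\{z\in L^\omega:\sigma\subseteq z\}$ is clopen. For $x$ in the Baire
space $D^{[m,\omega)}$ put
$\CV(x)=\{[\sigma]:\sigma\subseteq x\text{ finite}\}$.

Consider quadruples $(O,m,u,c)$, where $O\subseteq L^\omega$ is clopen,
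$m<\omega$, $u\in C(L^\omega)$ with $\|u\|\le1$, and $c\in\mathbb R$. A
\emph{witness} for $(O,m,u,c)$ at $x\in D^{[m,\omega)}$ is an $f\in M$ such that
\[
f(Tu)\ge c\quad\text{and}\quad\mu_f(O\cap V)\ge1\text{ for all }V\in\CV(x).
\]
Call the quadruple \emph{admissible} if it has a witness at every $x$.

If $x_l\to x$, then any cluster point of witnesses at the $x_l$ is a witness at
$x$. So the set of points having a witness is closed. If it contains all
extensions of some $\sigma\in D^{[m,m')}$, then $(O\cap[\sigma],m',u,c)$ is
admissible. By the Hahn--Banach theorem every point mass is of the form $\mu_f$,
so $(L^\omega,0,0,0)$ is admissible. Let $c^*\le K$ be the supremum of $c$ over
the admissible quadruples. We have shown:
\begin{itemize}
\item[$(*)$] if $c>c^*$, then the set of points at which $(O,m,u,c)$ has a
witness is closed and nowhere dense.
\end{itemize}

\begin{clm}\label{clm_conc}
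There is a quadruple $(O,m,u,c)$ with $c>c^*-\eta$ which has at every $x$ a
witness $f_x$ satisfying
\[
|\mu_{f_x}|\bigl(\{z\in O:z(m)\ne x(m)\}\bigr)\le\eta .
\]
\end{clm}

\begin{proof}
Start with an admissible quadruple with $c>c^*-\eta$ and any witnesses $f_x$. The
numbers $|\mu_{f_x}|(O\cap[x\restriction[m,k)])$ are nonincreasing in $k$. So from
some index $k(x)$ on, consecutive ones differ by at most $\eta$. By the Baire
category theorem there are $m'\ge m$ and $\sigma\in D^{[m,m')}$ such that
$\{x:k(x)\le m'\}$ is dense among the extensions of $\sigma$. Then
$(O\cap[\sigma],m',u,c)$ has the required witnesses on a dense set. The variation
of $\mu_f$ on a fixed clopen set is lower semicontinuous in $f$, so taking cluster
points gives such witnesses everywhere.
\end{proof}

Fix this quadruple and these witnesses. Let $\{x^p:p<\omega\}$ be dense in
$D^{[m+1,\omega)}$, and define
\begin{gather*}
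O_B=\{z\in O:z(m)\in B\},\qquad SB=T1_{O_B},\qquad f^p_d=f_{d^\frown x^p},\\
u_W=u\cdot(1-1_{O_{D\setminus W}}).
\end{gather*}
Let $Z_W$ consist of $Tu_W$, $SW$ and all the vectors $T1_{O\cap[\sigma]}$.
Property (1) is clear.

For (2), note that the functions $u_W\pm1_{O_{B\setminus W}}$ have norm at most
one. By $(*)$ there is $p$ such that none of the finitely many quadruples
\[
(O,\ m+1,\ u_W\pm1_{O_{B\setminus W}},\ c^*+\eta),\qquad W,B\in\mathcal F,
\]
has a witness at $x^p$. By Claim~\ref{clm_conc}, each $f=f^p_d$ with $d\in W$
satisfies
\[
f(Tu_W)\ge c^*-2\eta,\qquad f(SW)\ge1-\eta,\qquad
\mu_f(O\cap V)\ge1\text{ for }V\in\CV(x^p).
\]
These are closed conditions on $f\restriction Z_W$, so they hold for every $f$ as
in (2). Since such an $f$ is not a witness for either sign, we get
$|f(S(B\setminus W))|<3\eta$. Hence $f(SB)\ge1-4\eta$ if $W\subseteq B$, and
$f(SB)\le3\eta$ if $W\cap B=\emptyset$.
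\end{proof}

\section{Density $\aleph_1$}

\begin{thm}\label{thm_aleph1}
There are Banach spaces $Y_r$ of density $\aleph_1$, indexed by the nonempty sets
$r\subseteq\omega$, such that for every Banach space $X$ of density $\aleph_1$,
the space $Y_r$ embeds in $X$ for at most $\aleph_1$ many $r$.
\end{thm}

Here is the idea. We build into $Y_r$ one finite pattern for each $t\in r$, placed
on the countable ordinals in all possible ways. Suppose that embeddings of $Y_r$
and $Y_s$ nearly coincide on a certain finite tuple, and $t\in r\setminus s$. The
functionals which follow the pattern $t$ on the $r$ side induce measures on the
$s$ side which must imitate it. The patterns available there are very different
from $t$, so each imitation needs a fixed amount of new mass. After enough
repetitions the total mass exceeds the distortion.

\begin{proof}
Fix an integer $n\ge2$ for the moment. We identify a natural number with the set
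of its predecessors. The patterns come from sparse hypergraphs, obtained by the
usual deletion method (compare \cite{EH}). For $H\subseteq v^n$ and $g<g'<n$, let
$\Gamma(H,g,g')$ be the bipartite multigraph on two copies of $v$ with one edge
$(e(g),e(g'))$ for each $e\in H$.

\begin{clm}\label{clm_hyper}
There are $0<v_0<v_1<\cdots$ and $H_t\subseteq(v_t)^n$ with $|H_t|\ge2n^7v_t$,
such that the graphs $\Gamma(H_t,g,g')$ have no multiple edges and, for $t>0$, no
cycles of length at most $2v_{t-1}$.
\end{clm}

\begin{proof}
Let $h=v_{t-1}$, or $h=1$ if $t=0$. Choose $4n^7v$ points of $v^n$ independently
and uniformly. Consider cyclic sequences of $2i$ distinct indices, $1\le i\le h$,
whose consecutive points agree alternately in coordinates $g$ and $g'$. A given
sequence has this property with probability $v^{-2i}$. So the expected number of
such sequences, over all $g\neq g'$, is at most $n^2\sum_{i\le h}(4n^7)^{2i}$. For
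large $v$ this is less than $2n^7v$. Take an outcome with at most this many
sequences, and delete one point from each.
\end{proof}

\smallskip\noindent\emph{The spaces.}
The set $I$ of \emph{coordinates} consists of the \emph{selectors} $q<n$ and the
\emph{bits} $j=(q,g,\ell)\in n\times n\times n$. We call $q$ the \emph{round}.
Order $I$ by rounds. Within a round put the selector first and then the bits
lexicographically.

The \emph{slots of type $t$} are the pairs $(q,e)$ with $q<n$ and $e\in H_t$, and
the quadruples $(q,g,w,\ell)$ with $q,g,\ell<n$ and $w<v_t$. Order them by rounds.
Within a round put the pairs first, in some fixed order, and then the quadruples
lexicographically. A \emph{placement} $\pi$ of type $t$ assigns to each such slot
$\zeta$ countable ordinals $\alpha_\zeta<\alpha'_\zeta$, with
$\alpha'_\zeta<\alpha_{\zeta'}$ whenever $\zeta<\zeta'$.

Fix sets $U_\alpha\subseteq\omega$ for $\alpha<\omega_1$, strictly increasing
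modulo finite sets. For a placement $\pi$ of type $t$, the sets
\[
U^\pi(\zeta)=U_{\alpha'_\zeta}\setminus
\Bigl(U_{\alpha_\zeta}\cup\bigcup_{\zeta'<\zeta}U_{\alpha'_{\zeta'}}\Bigr)
\]
are pairwise disjoint, and $U^\pi(\zeta)$ equals
$U_{\alpha'_\zeta}\setminus U_{\alpha_\zeta}$ modulo a finite set. For a bit
$j=(q,g,\ell)$ let $B^\pi_j$ be the set of all $a\in\omega^I$ such that, for some
$e\in H_t$,
\[
a(q)\in U^\pi(q,e)\quad\text{and}\quad a(j)\in U^\pi(q,g,e(g),\ell).
\]

Let $D=\omega\times\omega^I$ and $C_k=\{k\}\times\omega^I$. For $i\in I$ and
$U\subseteq\omega$ let $[i,U]=\{(k,a)\in D:a(i)\in U\}$. Fix infinite sets
$A_\delta\subseteq\omega$, for $\omega\le\delta<\omega_1$, with pairwise finite
intersections. Given $r$, let $\langle\pi^r_{\delta,k}:k\in A_\delta\rangle$ list
all placements whose type is in $r$ and whose ordinals are below $\delta$. Put
\[
B^r_{\delta,j}=\bigcup_{k\in A_\delta}\{k\}\times B_j^{\pi^r_{\delta,k}} .
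\]
Let $\FB_{n,r}$ be the algebra of subsets of $D$ generated by all the sets
$B^r_{\delta,j}$, $C_k$, $[i,U_\alpha]$ and $[i,\{l\}]$ for $l<\omega$. It has
size $\aleph_1$ and contains the finite sets. Let $L_{n,r}$ be its Stone space.
Finally, $Y_r$ is the $c_0$-sum of the spaces $C(L_{n,r}^\omega)$ over $n\ge2$.

\smallskip\noindent\emph{Two embeddings.}
Let $\{x_\xi:\xi<\omega_1\}$ be dense in $X$, and let $X_\gamma$ be the closed
span of $\{x_\xi:\xi<\gamma\}$. Suppose $Y_r$ has a $K$-embedding in $X$. Put
$n=24K$ and apply Proposition~\ref{prp_exh} to the summand $C(L_{n,r}^\omega)$.
Denote the resulting additive map by $S_r$.

Take a continuous $\in$-chain of countable models, of length $\omega_1$, whose
first member contains $X$, the sequence $\langle x_\xi\rangle$, the construction
of $Y_r$ and everything given by the proposition. The intersections of these
models with $\omega_1$ form a club $E_r$. Let $N^r_\gamma$ be the model
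corresponding to $\gamma\in E_r$. By elementarity,
$X\cap N^r_\gamma\subseteq X_\gamma$.

Choose a limit point $\delta$ of $E_r$, and for each bit $j$ choose $\xi_j$ with
$\|S_rB^r_{\delta,j}-x_{\xi_j}\|<1/16$. There are $\aleph_1$ possibilities for
$(K,\delta,\langle\xi_j\rangle_j)$, and we will show that these data determine
$r$. So assume towards a contradiction that $r$ and $s$ have the same data, and
$t\in r\setminus s$. Then
\begin{equation}\label{eq_close}
\|S_rB^r_{\delta,j}-S_sB^s_{\delta,j}\|<\tfrac18\quad\text{for every bit }j.
\end{equation}

Both $E_r$ and $E_s$ are unbounded in $\delta$. So we can assign to the slots
$\zeta$ of type $t$, in their order, adjacent intervals
$J_\zeta=[\sigma_\zeta,\sigma'_\zeta)$ and ordinals
$\gamma^1_\zeta,\gamma^0_\zeta$ with
\[
\sigma_\zeta<\gamma^1_\zeta<\gamma^0_\zeta<\sigma'_\zeta<\delta,\qquad
\sigma_\zeta,\sigma'_\zeta\in E_s,\qquad \gamma^1_\zeta,\gamma^0_\zeta\in E_r .
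\]
Setting $\alpha_\zeta=\sigma_\zeta$ and $\alpha'_\zeta=\gamma^1_\zeta$ defines a
placement $\pi$. Since $t\in r$, we have $\pi=\pi^r_{\delta,k_0}$ for some
$k_0\in A_\delta$.

A \emph{play} is a function $\theta$ on $I$ with $\theta(q)\in H_t$ for selectors
and $\theta(j)\in\{0,1\}$ for bits. It assigns to each coordinate a slot and an
ordinal: for $j=(q,g,\ell)$,
\begin{align*}
\zeta(\theta,q)&=(q,\theta(q)), &
\gamma(\theta,q)&=\gamma^1_{\zeta(\theta,q)},\\
\zeta(\theta,j)&=(q,g,\theta(q)(g),\ell), &
\gamma(\theta,j)&=\gamma^{\theta(j)}_{\zeta(\theta,j)} .
\end{align*}
Both $\zeta(\theta,i)$ and $\gamma(\theta,i)$ increase strictly with $i\in I$.

\begin{clm}\label{clm_tree}
There are $F_\theta\in M$, one for each play, such that:
\begin{enumerate}
\item If $\theta$ and $\theta'$ coincide before $i\in I$, then $F_\theta$ and
$F_{\theta'}$ agree on $X_\gamma$, where
$\gamma=\min\{\gamma(\theta,i),\gamma(\theta',i)\}$.
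\item Let $j$ be a bit, let $\zeta=\zeta(\theta,j)$, and let $f\in M$ agree with
$F_\theta$ on $X_{\sigma'_\zeta}$. Then $f(S_rB^r_{\delta,j})\ge7/8$ if
$\theta(j)=1$, and $f(S_rB^r_{\delta,j})\le1/8$ if $\theta(j)=0$.
\end{enumerate}
\end{clm}

\begin{proof}
For a play $\theta$ and a bit $j$ of round $q$, with $\zeta=\zeta(\theta,j)$, put
\[
W_{\theta,j}=C_{k_0}\cap[q,U^\pi(q,\theta(q))]\cap
\begin{cases}
[j,U^\pi(\zeta)]&\text{if }\theta(j)=1,\\
[j,\omega\setminus U^\pi(\zeta)]&\text{if }\theta(j)=0.
\end{cases}
\]
This set is included in $B^r_{\delta,j}$ in the first case and disjoint from it in
the second. Its definition uses finitely many ordinals, all at most
$\gamma^1_\zeta$. So it belongs to $N^r_{\gamma^0_\zeta}$, and therefore
$Z_{W_{\theta,j}}\subseteq X_{\sigma'_\zeta}$. Take $p$ as in
Proposition~\ref{prp_exh}(2) for the finitely many sets $W_{\theta,j}$ and
$B^r_{\delta,j}$. To get (2), it suffices to have $F_\theta$ in the closure of
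$\{f^p_d:d\in W_{\theta,j}\}$ for every $j$.

Identify $I$ with $\{1,\dots,h\}$. For $\bar\alpha\in\omega_1^h$, let
$\Phi(\bar\alpha)$ be a cluster point of
$\langle f^p_{(k_0,a_m)}:m<\omega\rangle$, where $a_m(i)$ is the $m$-th element of
$U_{\alpha_i+1}\setminus U_{\alpha_i}$. We choose the function $\Phi$, and a
uniform ultrafilter $\CU$ on $\omega_1$, in the first model of the chain for $r$.
For $\gamma\in E_r$, extend $\{A\cap\gamma:A\in\CU\cap N^r_\gamma\}$ to an
ultrafilter $\CU_\gamma$ on $\gamma$. It contains the tails of $\gamma$, and a
bounded real function on $\omega_1$ belonging to $N^r_\gamma$ has the same limit
along $\CU_\gamma$ as along $\CU$. Writing $\gamma_i=\gamma(\theta,i)$, define
\[
F_\theta=\lim_{\alpha_1\to\CU_{\gamma_1}}\cdots\lim_{\alpha_h\to\CU_{\gamma_h}}
\Phi(\alpha_1,\dots,\alpha_h).
\]
If each $\alpha_i<\gamma_i$ is large enough, then $(k_0,a_m)\in W_{\theta,j}$ for
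all but finitely many $m$. So $F_\theta$ lies in the required closures.

For (1), let $\Phi_h=\Phi$ and
$\Phi_{i-1}(\alpha_1,\dots,\alpha_{i-1})=
\lim_{\alpha\to\CU}\Phi_i(\alpha_1,\dots,\alpha_{i-1},\alpha)$.
If $\alpha_1,\dots,\alpha_{i-1},\xi<\gamma_i$, then the function
$\alpha\mapsto\Phi_i(\alpha_1,\dots,\alpha_{i-1},\alpha)(x_\xi)$ belongs to
$N^r_{\gamma_i}$. By downward induction on $i$, it follows that $F_\theta$ agrees
on $X_{\gamma_i}$ with
\[
\lim_{\alpha_1\to\CU_{\gamma_1}}\cdots\lim_{\alpha_{i-1}\to\CU_{\gamma_{i-1}}}
\Phi_{i-1}(\alpha_1,\dots,\alpha_{i-1}).
\]
This depends only on the moves before $i$.
\end{proof}

\smallskip\noindent\emph{The $s$ side.}
From now on write $L=L_{n,s}$ and $B_{\beta,j}=B^s_{\beta,j}$. Let $\nu_\theta$ be
the Radon measure on $L$ with $\nu_\theta(B)=F_\theta(S_sB)$ for clopen $B$. It
has norm at most $K$.

Call a coordinate $i$ \emph{principal} for $z\in L$ if $z\in[i,\{l\}]$ for some
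$l<\omega$, and in this case put $\pos_i(z)=0$. Otherwise let $\pos_i(z)$ be the
least $\alpha$ with $z\in[i,U_\alpha]$, or $\omega_1$ if there is none. For
nonprincipal $i$ we have $z\in[i,U_\alpha]$ exactly when $\alpha\ge\pos_i(z)$. For
a bit $j$ of round $q$ and $\sigma\in E_s\cap\delta$, put
\[
G^\sigma_j=\Bigl\{z\in\bigcup_{k<\omega}(B_{\delta,j}\cap C_k):
\pos_q(z)<\sigma\text{ and }\pos_j(z)<\sigma\Bigr\}.
\]
Here the union is a union of clopen subsets of $L$.

Since $N^s_\sigma$ is countable, elementarity gives infinite ordinals
$\beta_m<\sigma$, $m<\omega$, such that every set in $N^s_\sigma$ which contains
$\delta$ contains all but finitely many $\beta_m$. We say that such a sequence
\emph{reflects $\delta$ at $\sigma$}. Note that it converges to $\sigma$.

\begin{clm}\label{clm_lim}
If $\langle\beta_m\rangle$ reflects $\delta$ at $\sigma$, then
$1_{B_{\beta_m,j}}\to1_{G^\sigma_j}$ pointwise on $L$.
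\end{clm}

\begin{proof}
A point lying in no $C_k$ belongs to at most one $B_{\beta,j}$, because the
$A_\beta$ are almost disjoint. So let $z\in C_k$. If $k\notin A_\delta$, then
eventually $k\notin A_{\beta_m}$, and both sides vanish. If $\pos_i(z)\ge\sigma$
for $i=q$ or $i=j$, then $z\notin[i,U_\alpha]$ for all $\alpha<\sigma$, and again
both sides vanish.

In the remaining case, eventually $k\in A_{\beta_m}$ and $\pi^s_{\beta_m,k}$ has
the type of $\pi^s_{\delta,k}$. Let $\alpha$ be an ordinal of the latter
placement, and let $\alpha^m$ be the corresponding ordinal of the former. It is
enough to show that for $i\in\{q,j\}$, eventually
\[
z\in[i,U_{\alpha^m}]\iff z\in[i,U_\alpha].
\]
If $\alpha<\sigma$, then eventually $\alpha^m=\alpha$. If $z\in[i,\{l\}]$, then
eventually $l\in U_{\alpha^m}$ exactly when $l\in U_\alpha$. If $\alpha\ge\sigma$
and $i$ is not principal, then eventually $\alpha^m>\pos_i(z)$, so both statements
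are true.
\end{proof}

\begin{clm}\label{clm_transfer}
Let $j$ be a bit and let $\zeta=\zeta(\theta,j)$.
\begin{enumerate}
\item $\nu_\theta(G_j^{\sigma_\zeta})$ depends only on the moves of $\theta$
before $j$.
\item $\nu_\theta(G_j^{\sigma'_\zeta})$ is at least $3/4$ if $\theta(j)=1$, and at
most $1/4$ if $\theta(j)=0$.
\end{enumerate}
\end{clm}

\begin{proof}
By Claim~\ref{clm_lim} and dominated convergence,
\[
\nu_\theta(G^\sigma_j)=\lim_mF_\theta(S_sB_{\beta_m,j})
\]
whenever $\langle\beta_m\rangle$ reflects $\delta$ at $\sigma$. The vectors on the
right are in $X_\sigma$. Since $\zeta$ is determined by the moves before $j$, part
(1) follows from Claim~\ref{clm_tree}(1).

For (2), let $\sigma=\sigma'_\zeta$ and suppose $\theta(j)=1$. By
Claim~\ref{clm_tree}(2) and \eqref{eq_close}, every $f\in M$ which agrees with
$F_\theta$ on $X_\sigma$ satisfies $f(S_sB_{\delta,j})>3/4$. By compactness, this
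inequality holds throughout some set $M'$ with $F_\theta\in M'\subseteq M$,
defined by finitely many conditions ``$f(x_\xi)\in R$'', where $\xi<\sigma$ and
$R$ is a closed rational interval. The set
\[
\{\beta:f(S_sB_{\beta,j})>3/4\text{ for all }f\in M'\}
\]
belongs to $N^s_\sigma$ and contains $\delta$. So it contains almost all
$\beta_m$, and the limit is at least $3/4$. The case $\theta(j)=0$ is the same.
\end{proof}

For $e\in H_t$ and $j=(q,g,\ell)$ put
\[
\Delta_{e,j}=G_j^{\sigma'_\zeta}\setminus G_j^{\sigma_\zeta},\qquad
\text{where }\zeta=(q,g,e(g),\ell).
\]
The last claim will let us force mass onto each of these sets. The next one, where
we use $t\notin s$, says that they seldom overlap much.

\begin{clm}\label{clm_bad}
For all $q<n$ and $k<\omega$ there is a set $\mathrm{Bad}(q,k)\subseteq H_t$ of
size at most $|H_t|/n$ with the following property. If
$e\in H_t\setminus\mathrm{Bad}(q,k)$, then each $z\in C_k$ belongs to
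$\Delta_{e,j}$ for at most $2n$ of the $n^2$ bits $j$ of round $q$.
\end{clm}

\begin{proof}
If $k\notin A_\delta$, take the empty set. Otherwise let $\pi'=\pi^s_{\delta,k}$.
Its type $t'$ is in $s$, so $t'\ne t$. For a slot $\zeta$ of type $t'$, let
$J'_\zeta$ be the interval $(\alpha_\zeta,\alpha'_\zeta]$ given by $\pi'$.

For $g<n$ and $\ell<\ell'<n$, say that $w<v_t$ and $w'<v_{t'}$ are
\emph{$(g,\ell,\ell')$-matched} if $J_{(q,g,w,\ell)}$ meets $J'_{(q,g,w',\ell)}$
and $J_{(q,g,w,\ell')}$ meets $J'_{(q,g,w',\ell')}$. This relation is a partial
bijection. Indeed, suppose $w$ is matched with $w'_1<w'_2$. Since
$J'_{(q,g,w'_1,\ell')}$ lies below $J'_{(q,g,w'_2,\ell)}$, some point of
$J_{(q,g,w,\ell')}$ lies below some point of $J_{(q,g,w,\ell)}$, which is
impossible. The other direction is symmetric.

Put $e$ in $\mathrm{Bad}(q,k)$ if there are $e'\in H_{t'}$ and $g_1<g_2$ such
that, for $a=1,2$, the vertices $e(g_a)$ and $e'(g_a)$ are
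$(g_a,\ell_a,\ell'_a)$-matched for some $\ell_a<\ell'_a$. Fix the six numbers
$g_a,\ell_a,\ell'_a$. The corresponding $e$ are the edges of a subgraph of
$\Gamma(H_t,g_1,g_2)$, and the two partial bijections embed this subgraph in
$\Gamma(H_{t'},g_1,g_2)$. So it has at most $2v_{\min\{t,t'\}}$ vertices, and by
Claim~\ref{clm_hyper} for $\max\{t,t'\}$ it is a forest. It therefore has at most
$2v_t\le|H_t|/n^7$ edges. Summing over the at most $n^6$ choices gives the bound
on $|\mathrm{Bad}(q,k)|$.

Now let $e\notin\mathrm{Bad}(q,k)$, and let $z\in C_k$ belong to some
$\Delta_{e,j}$ of round $q$. There is a unique $e'\in H_{t'}$ with
$z\in[q,U^{\pi'}(q,e')]$. If $z\in\Delta_{e,j}$ for $j=(q,g,\ell)$, then
$J_{(q,g,e(g),\ell)}$ contains $\pos_q(z)$ or $\pos_j(z)$. The first alternative
holds for at most one $j$. In the second, $\pos_j(z)>0$, so $j$ is not principal.
Then $z\in B_{\delta,j}$ gives $\pos_j(z)\in J'_{(q,g,e'(g),\ell)}$, so the two
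intervals meet. As $e$ is not bad, there is at most one $g$ for which this happens
for two or more $\ell$. The total is at most $1+n+(n-1)=2n$.
\end{proof}

\smallskip\noindent\emph{The contradiction.}
For $q<n$ let $\sigma(q)$ be the left end of the first interval $J_\zeta$ of round
$q$, and let $\sigma(n)$ be the right end of the last interval. Let $\Sigma_q$ be
the $\sigma$-algebra on $L$ generated by the clopen sets in $N^s_{\sigma(q)}$, and
let $m_{\theta,q}$ be the variation of the measure
$\nu_\theta\restriction\Sigma_q$. Then $m_{\theta,q}\le m_{\theta,q+1}$ on
$\Sigma_q$, and $m_{\theta,n}(L)\le K$. By Claim~\ref{clm_tree}(1), $m_{\theta,q}$
depends only on the rounds of $\theta$ before $q$.

We construct a play $\theta$ round by round, writing $m_q$ for $m_{\theta,q}$.
Suppose the rounds before $q$ have been played. For $e\in H_t$ let
\[
R_e=\bigcup\{C_k:e\in\mathrm{Bad}(q,k)\}\in\Sigma_q .
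\]
By Claim~\ref{clm_bad}, the average of $m_q(R_e)$ over $e\in H_t$ is at most
$K/n$. Choose $\theta(q)=e$ with $m_q(R_e)\le K/n$.

Next choose the bits $j$ of this round in order. With $\zeta=\zeta(\theta,j)$, put
$\theta(j)=1$ if $\nu_\theta(G^{\sigma_\zeta}_j)\le1/2$, and $\theta(j)=0$
otherwise. This makes sense by Claim~\ref{clm_transfer}(1). By
Claim~\ref{clm_transfer}(2) we get $|\nu_\theta(\Delta_{e,j})|\ge1/4$, however the
play continues. The sets $\Delta_{e,j}$ lie in $\bigcup_kC_k$, and they belong to
$\Sigma_{q+1}$ by Claim~\ref{clm_lim}. Summing over the bits of round $q$ and
using Claim~\ref{clm_bad},
\[
\frac{n^2}{4}\le\sum_jm_{q+1}(\Delta_{e,j})\le2nK+n^2m_{q+1}(R_e).
\]
Since $n=24K$, it follows that
\[
m_{q+1}(L)-m_q(L)\ge m_{q+1}(R_e)-m_q(R_e)\ge\frac14-\frac{3K}{n}=\frac18 .
\]
After $n$ rounds we have $K\ge m_n(L)\ge n/8=3K$, a contradiction.
\end{proof}

\begin{cor}\label{cor_ch}
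For $\lambda=\aleph_1$, all five statements of Fact~\ref{fct_exist} are equivalent
to CH.
\end{cor}

\begin{proof}
The first statement is CH. If the last holds, then all $2^{\aleph_0}$ spaces $Y_r$
embed in one space of density $\aleph_1$, so $2^{\aleph_0}=\aleph_1$ by
Theorem~\ref{thm_aleph1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Part (1) is Corollary~\ref{cor_ch} and part (3) is Corollary~\ref{cor_far}(2). Let
$\lambda$ be regular. By Corollary~\ref{cor_far}(1), $2^\nu\le\lambda$ whenever
$\nu^+<\lambda$. If $\lambda$ is a limit cardinal, this gives
$\lambda^{<\lambda}=\lambda$. If $\lambda=\mu^+$, it gives $2^{<\mu}\le\lambda$.
Finally, if $\mu=\aleph_0$, then $\lambda^{<\lambda}=\lambda$ by (1).
\end{proof}

\begin{rmk}
\begin{enumerate}
\item Brech and Koszmider \cite{BK2} ask whether, in the nonseparable case, an
isometrically universal Banach space exists exactly when a universal Boolean
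algebra does. Corollary~\ref{cor_ch} gives a positive answer at $\aleph_1$.
\item Let $\lambda<2^{\aleph_0}$ be regular and uncountable. By
Theorems~\ref{thm_far} and~\ref{thm_aleph1}, one needs at least $2^{\aleph_0}$
spaces of density $\lambda$ in order to embed each space of density $\lambda$ in
one of them. If $2^\lambda=2^{\aleph_0}$, for instance under Martin's axiom, this
is the exact number.
\end{enumerate}
\end{rmk}

\begin{dsc}\label{dsc_open}
The cleanest answer to Question~\ref{qst_main} would be that an isomorphically
universal space of density $\lambda$ exists if and only if $2^{<\lambda}=\lambda$.
We have proved this for every infinite $\lambda$ outside two classes:
\begin{itemize}
\item $\lambda=\mu^+$, where $\mu$ is uncountable and
$2^{<\mu}\le\lambda<2^\mu$;
\item $\lambda=\aleph_\lambda$ is singular and is not a strong limit.
\end{itemize}
We do not know the answer for these cardinals. In the first class, the guessing
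sequences of Section 2 would have to be longer than Fact~\ref{fct_guess} provides,
and finite patterns as in Section 4 distinguish only $2^{\aleph_0}$ spaces. The
simplest remaining case is $\lambda=\aleph_2$ with
$2^{\aleph_0}\le\aleph_2<2^{\aleph_1}$.
\end{dsc}

\end{document}
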